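\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
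\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\ch}{ch}

\title[Cones of divisors via theta divisors]{Cones of divisors on moduli of sheaves on a del Pezzo surface, via theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}
\noindent Let $S$ be a smooth del Pezzo surface, with canonical class $K$, and set $H:=-K$ and $\delta:=H^2$. Building on work of Mukai \cite{Muk}, Casagrande, Codogni and Fanelli described all the divisors on one family of moduli spaces of sheaves on $S$.

\begin{thm}[\cite{CCF}, Th.~1.3]\label{CCF}
Let $\delta=1$, and let $M$ be the moduli space of $H$-semistable sheaves of rank $2$ with $c_1=H$ and $c_2=2$. The determinant map $\rho\colon H^2(S,\R)\to H^2(M,\R)$ is an isomorphism. It sends the cone $\mathcal E$ spanned by the conics onto $\Eff(M)$, an explicit subcone $\Pi$ onto $\Mov(M)$, and the chambers of polarizations onto the Mori chambers.
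\end{thm}

We extend this description of divisors by stability to \emph{every} del Pezzo surface and \emph{every} positive rank. Polarizations no longer suffice: for instance, a Hilbert scheme of points does not depend on the polarization. Their role is taken by sheaves which are cohomologically orthogonal to the sheaves being parametrized. We treat:
\begin{enumerate}[A.]
\item the effective cone and the fixed divisors;
\item the stable base locus of an arbitrary effective class;
\item a cohomological criterion for Bridgeland semistability.
\end{enumerate}

\subsection*{A. The effective cone}
Unless stated otherwise, a (semi)stable sheaf is a torsion free sheaf which is slope (semi)stable for $H$, and $\mu=c_1\cdot H/r$. Fix a class $v\in K(S)$ of rank $r(v)\geq1$, and let $\U=\U(v)$ be the stack of semistable sheaves of class $v$. Throughout the paper we assume:
\begin{equation}\label{hyp}
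\U\text{ contains a stable sheaf, }\ \chi(v,v)<0,\ \text{ and }\ \chi(v,v)<-1\text{ if }r(v)=1.
\end{equation}
The inequalities only leave out moduli spaces which are points, curves, or $S$ itself. Let $N^1(\U)$ be the real vector space of divisor classes on $\U$, and $v^\perp$ the space of real linear forms on $K(S)$ vanishing on $v$. The {\bf determinant map} $\rho\colon v^\perp\to N^1(\U)$ sends $\theta_W:=\chi(W,-)$ to $\det\RHom(W,\mathcal F)^{-1}$, where $\mathcal F$ is the universal sheaf.

\begin{definition}\label{test}
A {\bf test object} is a direct sum of objects $W$ with $\chi(W,v)=0$, each of which is:
\begin{enumerate}[$\bullet$]
\item a semistable vector bundle of slope $<\mu(v)+\delta$, or
\item $G[-1]$, for a semistable vector bundle $G$ of slope $>\mu(v)$, or
\item $G[-1]$, for a vector bundle $G$ on a smooth curve in $S$.
\end{enumerate}
We say that $W$ is {\bf orthogonal} to $E$ if $\RHom(W,E)=0$.
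\end{definition}

For a test object $W$ and $E\in\U$, the complex $\RHom(W,E)$ sits in degrees $0$ and $1$. So if $W$ is orthogonal to the general sheaf, the sheaves to which it is not orthogonal form a {\bf theta divisor} $\Theta_W$, of class $\rho(\theta_W)$. Let $\mathcal E(v)\subset v^\perp$ be the convex cone spanned by these forms $\theta_W$. Let $\Pi(v)\subset\mathcal E(v)$ be the subcone spanned by the rays whose theta divisors have no common component.

One further divisor occurs in low rank. Let $B\subset\U$ be the divisor of non-reduced subschemes if $r(v)=1$, the divisor (possibly zero) of sheaves which are not locally free if $r(v)=2$, and zero if $r(v)\geq3$.

\begin{thm}[see \ref{proofs}]\label{main}
Let $S$ be any del Pezzo surface, and $v$ any class satisfying \eqref{hyp}.
\begin{enumerate}[$(a)$]
\item The map $\rho$ is surjective. It is an isomorphism if some sheaf in $\U$ is not locally free.
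\item $\Eff(\U)=\rho(\mathcal E(v))+\R_{\geq0}B$ and $\Mov(\U)=\rho(\Pi(v))$.
\item Every fixed prime divisor $D\neq B$ is the support of a theta divisor $\Theta_W$. Up to shift, one can take $W$ to be an exceptional sheaf, or else a vector bundle on a nef curve.
\end{enumerate}
\end{thm}

\begin{corollary}[see \ref{proofs}]\label{anyL}
Let $L$ be ample, and let $M\not\cong S$ be a moduli space of Gieseker $L$-semistable sheaves of positive rank on $S$. Suppose that $\dim M\geq2$ and that the strictly semistable sheaves have codimension at least $2$. Then the cone of effective Weil divisors of $M$ is spanned by theta divisors and $B$.
\end{corollary}

In the case of Th.~\ref{CCF}, the fixed divisor associated in \cite{CCF} to a conic $C$ is the theta divisor of the line bundle $\ol_S(H-C)$.

For $S=\pr^2$, Cor.~\ref{anyL} is due to Huizenga \cite{Hui} in rank one and to Coskun, Huizenga and Woolf \cite{CHW} in general; see also \cite{CHK}. For other del Pezzo surfaces we know of it only in examples, namely the Hilbert schemes studied by Bertram and Coskun \cite{BC} and the cases on $\pr^1\times\pr^1$ treated by Ryan \cite{Rya}. Araujo, Castravet, Kaur and Martinelli \cite{ACKM} extend Th.~\ref{CCF} in another direction: they keep the Chern classes, and blow up more points.

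\subsection*{B. Base loci and stability}
The next result is the counterpart of the last assertion of Th.~\ref{CCF}. It holds on the whole effective cone, boundary included.

\begin{thm}[see \ref{proofs}]\label{base}
Let $\xi\in N^1(\U)$ be a non-zero rational effective class, with stable base locus $\SB(\xi)$.
\begin{enumerate}[$(a)$]
\item $\SB(\xi)$ is the intersection of the divisors $\Theta_W+kB$, $k\geq0$, whose class is a positive multiple of $\xi$.
\item If $\xi$ is movable, then $\xi=\rho(\theta)$ for a form $\theta$ such that $\U\smallsetminus\SB(\xi)$ is the locus of $\theta$-semistable sheaves. This means slope semistability for a nef divisor if $\theta(\pt)=0$, and Bridgeland semistability otherwise. In the latter case the model of $\xi$ is a connected component of the Bridgeland moduli space of class $v$.
\end{enumerate}
\end{thm}

On $\pr^2$, the correspondence between base loci and Bridgeland walls was proposed in \cite{ABCH} and proved, for primitive classes, by Li and Zhao \cite{LZ1}.

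\subsection*{C. Semistability and orthogonality}
By a theorem of Faltings \cite{Fal}, a vector bundle on a smooth projective curve is semistable if and only if some non-zero bundle is orthogonal to it. Our source of theta divisors is an analogue for the abelian categories $\A_{\theta,\beta}$ of Bridgeland semistable objects on $S$. These categories, and admissible forms, are defined in \S\ref{prelim}.

\begin{thm}[see \S\ref{secorth}]\label{faltings}
Let $\theta=\chi(w,-)$ be rational and admissible, and let $E\in\Coh^\beta$. Then $E\in\A_{\theta,\beta}$ if and only if some semistable vector bundle, whose class is a positive multiple of $w$, is orthogonal to $E$.
\end{thm}

The model for these results is the theory of semi-invariants of quivers \cite{Sch1,Sch2,CB,DW}. We do not resolve the general sheaf by an exceptional collection, as is done in \cite{CHW,Rya}. Instead we join a given effective class to the anticanonical class of $\U$, and show that each obstruction to stability met along the way is itself a theta divisor inside the base locus (\S\ref{secflow}).

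Two points remain open. We have no closed formula for the extremal rays of $\mathcal E(v)$, such as \cite{CCF} and \cite{CHW} obtain in their cases. We also expect, but do not prove, that exceptional sheaves always suffice in Th.~\ref{main}$(c)$.

The ground field is $\C$.

\section{Preliminaries on Chern characters and stability conditions}\label{prelim}
\noindent Here we single out a set of linear forms on $K(S)$, and attach to each of them a hereditary abelian category.

\subsection{Notation}
We write $\pt\in K(S)$ for the class of a point, and set
$$d:=c_1\cdot H,\quad\nu:=c_1/r,\quad\Delta:=\nu^2/2-\ch_2/r,\quad q(x):=-\chi(x,x)=r^2(2\Delta-1).$$
Let $(x,y)$ be the symmetric bilinear form of $q$. With $\zeta=\nu(y)-\nu(x)$, Riemann--Roch and Serre duality give
\begin{gather}
\chi(x,y)=r(x)r(y)\bigl(1-\Delta(x)-\Delta(y)+\tfrac12(\zeta^2+\zeta\cdot H)\bigr),\label{RR}\\
\chi(x,y)-\chi(y,x)=r(x)d(y)-d(x)r(y),\qquad\chi(x,y(K))=\chi(y,x).\label{skew}
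\end{gather}
We have $q\equiv r+d+rd\pmod 2$, so a class with $q=0$ has $r$ and $d$ even. The Hodge index inequality $\zeta^2\leq(\zeta\cdot H)^2/\delta$, and Bogomolov's inequality $\Delta\geq0$ for semistable sheaves, are used without comment. The \emph{slopes} of a sheaf are those of its Harder--Narasimhan factors, torsion having slope $+\infty$. A \emph{brick} is an object with only scalar endomorphisms.

An exceptional object on $S$ is a shift of a stable vector bundle, or of a line bundle $\ol_\ell(k)$ on a $(-1)$-curve \cite{KO}. A stable sheaf has $q\geq-1$, so if $\Delta<1/2$ it is exceptional and $\Delta=1/2-1/(2r^2)$. Semistable sheaves of class $x$ form a smooth stack of dimension $q(x)$. Those with $E^{**}/E$ of length $l$ have codimension at least $l(r-1)$ in it, because the Quot scheme of length $l$ quotients of a bundle has dimension $l(r+1)$ \cite{EL}. So in rank at least $2$ the general one is locally free.

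\subsection{Admissible forms}
Every linear form on $K(S)$ is $\theta_w=\chi(w,-)$ for a unique real class $w$, and $\theta_w(\pt)=r(w)$. Suppose that $\theta=\theta_w$ has $\theta(\pt)>0$, and rescale so that $r(w)=1$. Set $b=b(\theta):=\mu(w)$ and $a:=b-\delta$. Then
\begin{equation}\label{twist}
\theta(x(K))=\theta(x)+b\,r(x)-d(x).
\end{equation}
For a semistable sheaf $x$ put $\Phi_\theta(x):=\min\{\theta(x),\theta(x(K))\}$, so that
\begin{equation}\label{Phi}
\Phi_\theta(x)/r(x)=1-\Delta(w)-\Delta(x)+\tfrac12(\zeta^2-|\zeta\cdot H|),\qquad\zeta=\nu(x)-\nu(w).
\end{equation}
The last term is $\leq0$ if $|\zeta\cdot H|\leq\delta$, and $<0$ if $0<|\zeta\cdot H|<\delta$.

\begin{definition}
Let $m(\theta)$ be the supremum of $\theta(x)/r(x)$ over the semistable sheaves with slope in $[a,b]$. We call $\theta$ {\bf admissible} if $m(\theta)\leq0$.
\end{definition}

For any $\beta\in(a,b)$, $m(\theta)$ is also the supremum of $\Phi_\theta/r$ over the semistable sheaves with slope in $(\beta,\beta+\delta]$. A lower bound on $\Phi_\theta/r$ confines $x/r(x)$ to a compact set, by \eqref{Phi}. Hence $m$ is continuous. Note that $\theta$ is admissible whenever $\Delta(w)\geq1$.

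\begin{lemma}\label{adm}
\begin{enumerate}[$(a)$]
\item If $G$ is a stable sheaf with $q(G)\geq0$, then $\theta_G$ is admissible.
\item Let $\theta$ be admissible, and let $\lambda$ be a combination of $r$ and $d$ which is negative on sheaves with slope in $[a,b]$. Then $m(\theta+\lambda)<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ In rank one $\Delta(G)\geq1$. Otherwise we may assume that $G$ is locally free. Let $x$ be stable with slope in $[a,b]$. Then $\Hom(G,x)=\Ext^2(G,x)=0$, unless $x\cong G$ or $x$ has finite colength in $G(K)$. In these two cases $\chi(G,x)\leq-q(G)$.

$(b)$ Let $x$ have slope in the interval of $\theta':=\theta+\lambda$. By \eqref{twist} for $\theta'$, we have $\theta'(x)\leq\theta'(x(kH))$ for every integer $k$. Choose $k$ such that $x(kH)$ has slope in $[a,b]$.
\end{proof}

The following is a weak form of the theorem of Dr\'ezet and Le Potier \cite{DLP}; see \cite{LeZ} for precise results when $\delta\geq3$. We need it in every degree.

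\begin{proposition}\label{exist}
If $\theta_w$ is admissible, then $\Delta(w)\geq1/2$. If moreover $w$ is rational, some multiple of $w$ is the class of a semistable vector bundle.
\end{proposition}
\begin{proof}
Suppose first that $w$ is rational and that $\eps:=\Delta(w)-1/2\geq0$.

We construct a torsion free sheaf with class a multiple of $w$ and slopes in $(b-\delta,b+\delta)$. Let $R$ be the covering radius of the lattice $H^\perp\subset\Pic(S)$. For $\delta=1,\dots,7$ one has $R^2=1,\frac32,\frac43,\frac54,\frac65,\frac76,\frac87$; see \cite[Ch.~4]{CS} for the root lattices. For $\mathbb F_1$, $\pr^1\times\pr^1$ and $\pr^2$ one has $R^2=2,\frac12,0$. Put $k_1=\lfloor b\rfloor-\delta+1$ and $k_2=\lceil b\rceil+\delta-1$. On the last two surfaces, take instead the degrees $k_1\leq b\leq k_2$ of line bundles which are nearest to $b$.

The line bundles of degree $k_i$ project onto a translate of $H^\perp$. The projection of $\nu(w)$ is a rational convex combination of the vertices of a Delaunay cell, with mean squared distance at most $R^2$. Mixing the two degrees, we get a direct sum $V$ of line bundles with $\nu(V)=\nu(w)$ and
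$$2\Delta(V)\leq R^2-(b-k_1)(k_2-b)/\delta\leq1.$$
A suitable subsheaf of finite colength in a power of $V$ is the required sheaf.

Let $W$ be general in a component of the stack of sheaves through this one, and suppose that it has Harder--Narasimhan factors $y_1,\dots,y_k$ with $k\geq2$. The component has dimension at least $-\chi(W,W)$. Since $\Ext^2(y_i,y_j)=0$ for $i\geq j$, its dimension is also at most $-\sum_{i\geq j}\chi(y_i,y_j)$. Thus
$$\Sigma:=\frac2{r(W)^2}\sum_{i<j}\chi(y_i,y_j)\geq0.$$
Set $p_i=r(y_i)/r(W)$, $t_i=\mu(y_i)-b\in(-\delta,\delta)$ and $f_i=-\Phi_\theta(y_i)/r(y_i)\geq0$. With $T=\frac12\sum p_i|t_i|$, we have $\sum p_it_i=0$ and $\sum p_if_i=2\eps+T$. By \eqref{skew} and \eqref{Phi},
$$\Sigma\leq-2\eps+\sum_ip_i^2\bigl(2f_i-2\eps+t_i^2/\delta-|t_i|\bigr)-\sum_{i<j}p_ip_j|t_i-t_j|.$$
Let $p$ be the largest of the $p_i$, and $t$ the corresponding $t_i$. By symmetry we may assume that $t\geq0$. Put $P=\sum_{t_i\geq0}p_i$. In the last sum, the pairs with one negative and one non-negative entry contribute $T$. The pairs formed by $t$ and another non-negative entry contribute at least $p(T-Pt)$. As some $t_i$ is negative, we obtain
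$$\Sigma<-2\eps(1-p)^2-(1-p)T+pt\,(P-p+pt/\delta).$$
Since $pt\leq T\leq\delta(1-P)$, the right hand side is $\leq0$, a contradiction. So $W$ is semistable, and $W^{\oplus2}$ deforms to a vector bundle.

Finally, suppose that an admissible $\theta_w$ has $\Delta(w)<1/2$. Raising $\Delta$ to $1/2$ makes $m$ negative, so there is a rational $w'$ with $\Delta(w')=1/2$ and $m(\theta_{w'})<0$. But the bundle just constructed for $w'$ has $\theta_{w'}(W)=0$.
\end{proof}

\begin{corollary}\label{signature}
Let $\theta$ be admissible and $\gamma\in(a,b)$. Then $q$ is negative definite on $\{\theta=0,\ d=\gamma r\}$, and has signature $(1,*)$ on $\ker\theta$. In particular, if $x,y\in\ker\theta$ are non-zero, with $q\geq0$ and with $d-\gamma r$ of the same sign, then $(x,y)\geq\sqrt{q(x)q(y)}$, and $(x,y)=0$ only if they are proportional.
\end{corollary}
\begin{proof}
On the subspace in question, use \eqref{RR} and $\Delta(w)\geq1/2$ for $r\neq0$, and the Hodge index theorem for $r=0$. The class in $\ker\theta$ with $r=0$ and $c_1=H$ has $q>0$.
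\end{proof}

\subsection{The categories $\A_{\theta,\beta}$}\label{cat}
Let $\Coh^\beta$ be the heart of complexes $E$ in degrees $-1,0$ such that $H^{-1}(E)$ has slopes $\leq\beta$ and $H^0(E)$ has slopes $>\beta$. Suppose that $\theta/r$ has a negative upper bound on the semistable sheaves with slope near $\beta$. Then, by Dell's description of geometric stability conditions \cite{Del}, the heart $\Coh^\beta$ with central charge $-\theta+i(d-\beta r)$ is a Bridgeland stability condition $\sigma_{\theta,\beta}$. It has the support property and varies continuously with $\theta$.

Let $\theta$ be admissible. By \eqref{Phi} and Prop.~\ref{exist}, a stable sheaf with slope in a compact part of $(a,b)$, and with $\theta/r$ close to $0$, is exceptional of bounded rank. So $\sigma_{\theta,\beta}$ exists for all $\beta\in(a,b)$ outside a discrete set. \emph{We always choose such a $\beta$, and take it rational.} Set
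$$\A_{\theta,\beta}:=\{E\in\Coh^\beta\mid\theta(E)=0,\text{ and }\theta\leq0\text{ on all subobjects of }E\}.$$
This is the abelian category of semistable objects of phase $1/2$. It has finite length, and its simple objects are the stable ones. Walls for a fixed class $e$ are locally finite. Hence, if $\theta'$ is close to $\theta$ and both vanish on $e$, then $\sigma_{\theta',\beta}$-(semi)stability of objects of class $e$ is $\theta'$-(semi)stability inside $\A_{\theta,\beta}$.

Part $(c)$ below adapts an argument of Li and Zhao \cite{LZ1,LZ2}.

\begin{lemma}\label{her}
Let $\theta$ be admissible and $E\in\A_{\theta,\beta}$.
\begin{enumerate}[$(a)$]
\item If $E$ is stable, it is of one of the following types:
\begin{enumerate}[\rm(I)]
\item a semistable sheaf with slope in $(\beta,b]$;
\item $x[1]$, with $x$ semistable of slope in $[a,\beta]$;
\item $H^{-1}(E)$ has slopes $<a$ and $H^0(E)$ has slopes $>b$.
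\end{enumerate}
\item If $E\in\Coh^\gamma$ with $\gamma\in[a,b]$, then $\theta\leq0$ on the subobjects of $E$ in $\Coh^\gamma$.
\item $\Ext^i(E',E)=0$ for all $i\geq2$, all $\beta'$, and all $E'\in\A_{\theta,\beta'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ If the last Harder--Narasimhan factor $x$ of $H^0(E)$ has slope $\leq b$, it is a quotient of $E$ with $\theta(x)\leq0$, so $E=x$. If the first factor $x$ of $H^{-1}(E)$ has slope $\geq a$, then in the same way $E=x[1]$.

$(b)$ Let $\gamma>\beta$. A subobject $N$ in $\Coh^\gamma$ lies in $\Coh^\beta$, and there the kernel of $N\to E$ is a sheaf with slopes in $(\beta,\gamma]$. Both kernel and image have $\theta\leq0$. Let now $\gamma<\beta$. A quotient $Q$ in $\Coh^\gamma$ lies in $\Coh^\beta$, and there the cokernel of $E\to Q$ is $T[1]$, where $T$ has slopes in $(\gamma,\beta]$. Thus $\theta(Q)\geq0$.

$(c)$ We may assume that $E$ and $E'$ are stable, and must show that $\Hom(E,E'(K)[j])=0$ for $j\leq0$. If $E'$ has type I, then $E'(K)\in\Coh^\beta[-1]$. If $E$ has type II, then $E(H)\in\Coh^{\beta'}[1]$. In both cases we are done.

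Otherwise $E$ and $E'(K)$ lie in $\Coh^a$, and we can take $j=0$. Let $I$ be the image of a morphism. By $(b)$ and \eqref{twist},
$$\theta(I)\geq0\geq\theta(I(H))=\theta(I)+(d-ar)(I).$$
So $\theta(I)=(d-ar)(I)=0$. Thus $H^0(I)$ has finite length, and $H^{-1}(I)$ is zero or semistable of slope $a$. It is zero, because $H^{-1}(E')(K)$ has slopes $<a$. Now $\theta(I)=0$ gives $I=0$.
\end{proof}

\subsection{Moduli}\label{moduli}
The objects of $\A_{\theta,\beta}$ of class $e$ form a stack $\M_{\theta,\beta}(e)$ of finite type \cite{Tod,PT}. For rational $\theta$ it has a proper good moduli space \cite{AHH}. The determinant class of $\theta$ descends to this space, and has positive degree on every curve \cite{BM}.

If $\theta$ is admissible, or close to a given admissible form, the stack is smooth of dimension $q(e)$ by Lemma \ref{her}. So its moduli space is normal. Let $\bigoplus E_i^{\oplus n_i}$ be a polystable object, and let $Q$ be its \emph{Ext-quiver}, with $\ext^1(E_i,E_j)$ arrows from $i$ to $j$. By the slice theorem \cite{AHR}, \'etale locally on the moduli space the stack is that of representations of $Q$ of dimension $(n_i)$. Also, as $\Ext^2$ vanishes, the iterated extensions of the $E_i$ form a category equivalent to that of nilpotent representations of $Q$.

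\section{Semistability and orthogonality}\label{secorth}
\noindent The proof of Th.~\ref{faltings} is a dimension count, as for quivers \cite{CB,BDF}. The additional point on a surface is to bound the images of maps $W\to E$ independently of the rank of $W$.

\begin{proof}[Proof of Th.~\ref{faltings}]
Let $W$ be a semistable sheaf with class a multiple of $w$. Since $W\in\Coh^\beta$ and $W(K)\in\Coh^\beta[-1]$, we have
\begin{equation}\label{amp}
\Ext^i(W,N)=0\quad\text{for all }N\in\Coh^\beta\text{ and }i\neq0,1.
\end{equation}
If $W$ is orthogonal to $E$, then $\Hom(W,N)=0$ for every subobject $N\subset E$, so $\theta(N)\leq0$. This implication does not require $W$ to be locally free.

Conversely, let $E\in\A_{\theta,\beta}$. Take a bundle $W_1$ as in Prop.~\ref{exist}, and $n$ such that $W_1(nH)$ is globally generated without higher cohomology. Let $W$ be a very general deformation of $W_1^{\oplus k}$; then $W(nH)$ is globally generated. It suffices to show that $\Hom(W,E)=0$ for $k\gg0$.

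Let $I$ be the image in $\Coh^\beta$ of a non-zero map $W\to E$. We claim that $\theta(I)$ is bounded below independently of $k$. By \eqref{RR}, $\theta$ is bounded above on the subsheaves of a fixed torsion free sheaf which have degree bounded below. This applies to $H^{-1}(I)\subset H^{-1}(E)$, because $(d-\beta r)(I)\leq(d-\beta r)(E)$. The sheaf $H^0(I)$ is a quotient of $W$, so its slopes are $\geq b>\beta$. Hence its rank, its degree, and the degree of its torsion are bounded. Therefore, for a bounded number $N_0$, there is a map $\ol_S(-nH)^{\oplus N_0}\to H^0(I)$ with cokernel of finite length. Its kernel has degree bounded below, so $\theta(H^0(I))$ is bounded below. This proves the claim.

The Harder--Narasimhan factors of $I$ for $\sigma_{\theta,\beta}$ have phases in $(0,1/2]$. By the claim and the support property, they have finitely many possible classes. So the objects $I$ are parametrized by a scheme of finite type, whose dimension $c$ is independent of $k$.

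Fix $I$. Deformations of a pair $(W,W\twoheadrightarrow I)$ with kernel $N$ are controlled by $\RHom(W,N)$. By \eqref{amp} these pairs form a stack of dimension $-\chi(W,N)=q(W)+r(W)\theta(I)$. As the surjection can be rescaled, the bundles $W$ which occur have codimension at least $1-r(W)\theta(I)$.

If $\theta(I)<0$, this exceeds $c$ for large $k$, since $\theta$ is rational. If $\theta(I)=0$, then $I\in\A_{\theta,\beta}$, so $W$ surjects onto one of the finitely many stable factors of $E$. This again happens in positive codimension. Thus there is no such $I$.
\end{proof}

\begin{corollary}\label{ample}
For $\theta$ rational and admissible, the determinant class of $\theta$ is ample on the moduli space of $\M_{\theta,\beta}(e)$.
\end{corollary}
\begin{proof}
By \eqref{amp} each $W$ gives a section of a multiple of this class. By Th.~\ref{faltings} the class is semiample, and it is positive on curves.
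\end{proof}

\section{The determinant map}\label{secdet}
\noindent We now show that $\rho$ is surjective, and compare sections on $\U$ with sections on Bridgeland moduli spaces.

\subsection{The Picard group}
We apply the diagonal argument of Ellingsrud and Str\o mme \cite{ES}, see also \cite{Mar}, to a space of pairs.

\begin{proposition}\label{pic}
For every class $e$ of positive rank, $\U(e)$ is irreducible or empty, and its regular functions are constant. The group $\Pic(\U(e))_\Q$ is spanned by determinant line bundles. In particular $\rho$ is surjective.
\end{proposition}
\begin{proof}
For $n\gg0$ the spaces $H^0(E(nH))$ form a vector bundle over $\U(e)$. Let $P$ be the open set of pairs $(E,s)$ such that $s\neq0$ lies in no proper saturated subsheaf of slope $\mu(e)$. These subsheaves form a bounded family, so the complement of $P$ has codimension at least $2$. Thus $P$ and $\U(e)$ have the same components, functions and Picard group. Moreover $P$ is the fine projective moduli space of stable pairs for a large constant stability parameter \cite{Lin}. It is smooth, of dimension $N=q(e)+\chi(e(nH))$.

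On $P\times P$ consider the complex with fibre
$$\RHom(E,E')\oplus\C\longrightarrow H^0(E'(nH)),\qquad(f,\lambda)\mapsto f(s)-\lambda s'.$$
Since $\Ext^2(E,E')=0$, it is represented by a map of vector bundles $C^0\to C^1$ whose ranks differ by $N-1$. If $f(s)=\lambda s'$, then $f$ is an isomorphism for $\lambda\neq0$, and $f=0$ for $\lambda=0$. So the degeneracy locus is the diagonal, and it has the expected codimension. By Porteous' formula, $c_N(C^1-C^0)$ is a positive combination of the components of the diagonal.

As $S$ has a full exceptional collection, $K(S\times P)=K(S)\otimes K(P)$. Hence $c_N(C^1-C^0)=\sum\alpha_j\boxtimes\alpha_j'$, where the $\alpha'_j$ are polynomials in the Chern classes of the K\"unneth components of the universal sheaf. Letting this correspondence act, we see that the $\alpha_j'$ span the rational Chow groups of $P$. In codimension $0$ this says that $P$ is connected, and in codimension $1$ it gives the Picard group. Finally, scalars act trivially on the line bundle of a divisor of $\U$, which is the condition $\theta(v)=0$.
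\end{proof}

From now on $F$ denotes a general sheaf in $\U$.

\subsection{The class $\kappa$, singular sheaves, and duality}\label{dual}
Set $\kappa_e:=r(e)d-d(e)r$ and $\kappa:=\kappa_v$. The class $\rho(\kappa)$ is the anticanonical class of $\U$. A multiple of it is base point free, and defines the birational map to the Donaldson--Uhlenbeck space \cite[\S8.2]{HL}. So $\rho(\kappa)$ is big, meaning that it lies in the interior of $\Eff(\U)$.

A form with $\theta(\pt)=0$ can be written $\theta=L\cdot(c_1-r\,\nu(v))$ for a unique divisor class $L$. We then write $\theta=\theta^L$.

Let $E\in\U$ be a point of $B$, or a sheaf of rank $\geq2$ which is not locally free. Vary the quotient $E^{**}\to E^{**}/E$ with fixed support cycle \cite{EL}. This gives a complete curve through $E$, on which $\rho(\theta)$ has degree $c\,\theta(\pt)$ for some $c>0$. Hence $E\in\SB(\rho(\theta))$ whenever $\theta(\pt)<0$. Moving one singular point along a curve $C\subset S$ gives a family on which $\rho(\theta^L)$ has degree $L\cdot C$. So $\rho$ is injective if such an $E$ exists. With Prop.~\ref{pic}, this proves Th.~\ref{main}$(a)$. Note also that $B$ is zero or prime, by Prop.~\ref{pic} for the class $v+\pt$ when $r(v)=2$.

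If $B=0$, dualizing identifies $\U(v)$ and $\U(v^\vee)$ outside subsets of codimension $2$. It replaces $\theta$ by $\theta^\vee(x):=-\theta(x^\vee)$, and so changes the sign of $\theta(\pt)$. It preserves $\kappa$, and replaces a test object $z$ by the test object $z'=z^\vee(H)[-1]$. We have
\begin{equation}\label{dualz}
\theta^\vee(z')=\theta(z(K)),\qquad\theta^\vee(z'(K))=\theta(z).
\end{equation}

\begin{definition}
A form $\theta\in v^\perp$ with $\theta(\pt)>0$ is {\bf good} if it is admissible, $b<\mu(v)$, and $F\in\A_{\theta,\beta}$. When $B=0$, a form with $\theta(\pt)<0$ is good if $\theta^\vee$ is good for $v^\vee$.
\end{definition}

By Lemma \ref{her}$(b)$ this does not depend on $\beta$. For good $\theta$, a sheaf $E\in\U$ is called $\theta$-semistable if $E\in\A_{\theta,\beta}$ in the first case, and if $E$ is locally free with $E^\vee\in\A_{\theta^\vee,\beta}$ in the second.

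\subsection{Divisors in Bridgeland moduli spaces}
The next argument is Schofield's, for Schur roots of quivers \cite{Sch2}.

\begin{lemma}\label{brick}
Let $\theta$ be admissible, and let $e\in\ker\theta$ have $r(e)\neq0$ and $\mu(e)\notin[a,b]$. Let $\mathfrak D\subset\M_{\theta,\beta}(e)$ be irreducible of codimension $c\leq1$, and suppose that its general object $E$ is a brick. Then $E=G$ if $r(e)>0$, and $E=G^\vee[1]$ if $r(e)<0$, for a semistable sheaf $G$. If $c=0$, then $G$ is stable, and $E$ is stable for $\theta+\eps\kappa_e$ when $0<\eps\ll1$.
\end{lemma}
\begin{proof}
Let $0\to X\to E\to Y\to0$ be exact in $\A_{\theta,\beta}$, with $X,Y\neq0$. The stack of such sequences has dimension $q(e)+\chi(X,Y)$, and its image contains the general point of $\mathfrak D$. So $\chi(X,Y)\geq-c$. Since $E$ is a brick, $\Hom(Y,X)=0$ and $\Ext^1(Y,X)\neq0$. Thus
\begin{equation}\label{schof}
\kappa_e(X)=\chi(Y,X)-\chi(X,Y)\leq c-1.
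\end{equation}
So $E$ is semistable for $\theta+\eps\kappa_e$, and stable if $c=0$.

For $s>0$ we have $m(\theta+s\kappa_e)<0$ by Lemma \ref{adm}$(b)$. So only type III occurs for these forms, and the category does not depend on $\beta$. Repeating the argument at each wall, we find that $E$ is semistable for all $s\geq0$. As $s\to\infty$ we reach the large volume limit, where the semistable objects have the stated form \cite[\S6]{MS}. Finally, \eqref{schof} also holds for a saturated subsheaf of $G$ with the same slope, and excludes it when $c=0$.
\end{proof}

\begin{lemma}\label{divisors}
Let $\M$ be a connected component of one of the smooth stacks $\M_{\theta,\beta}(v)$, containing a stable object, and let $M$ be its moduli space. Every prime divisor of $M$ is dominated by a prime divisor of $\M$ whose general object is a brick.
\end{lemma}
\begin{proof}
Suppose that the general point $\bigoplus_{i=1}^kE_i^{\oplus n_i}$ of the divisor is not stable. Put $l_i=\ext^1(E_i,E_i)$ and $o_i=\sum_{j\neq i}n_j\ext^1(E_i,E_j)$. The divisor has dimension $\sum l_i=q(v)$, so
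$$\sum_i\bigl(n_io_i+(l_i-1)(n_i^2-1)-1\bigr)=0.$$
This excludes $k=1$. The Ext-quiver has a simple representation of dimension $(n_i)$, so it is strongly connected, and $o_i\geq1$. If $l_i\geq1$, the $i$-th term is $\geq0$, with equality only if $n_i=o_i=1$. If $l_i=0$, it equals $n_i(o_i-n_i)=-n_i\chi(E_i,v)$. This is $\geq0$ because $E_i$ has no maps to a stable object of class $v$.

So $o_i=n_i$ for all $i$, and $n_i=1$ at the vertices with loops, of which there is at least one. Following the arrows, we see that all $n_i=1$ and that the quiver is an oriented cycle with loops. The divisor where one arrow of the cycle vanishes is the required one.
\end{proof}

\begin{proposition}\label{sections}
Let $\theta_0$ be good with $\theta_0(\pt)>0$. Let $\theta\in v^\perp$ be rational, and either equal to $\theta_0$, or close to $\theta_0$ and such that $F$ is $\sigma_{\theta,\beta}$-stable. Let $\M$ be the component of $\M_{\theta,\beta}(v)$ containing $F$, and $M$ its moduli space. For $n$ sufficiently divisible:
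\begin{enumerate}[$(a)$]
\item the determinant line bundle of $n\theta$ has the same sections on $\U$ and on $M$;
\item if $E\in\U$ and $G\subset E$ in $\Coh^\beta$, every such section vanishes to order at least $n\theta(G)$ at $E$, along any smooth curve through $E$ which meets $\M$.
\end{enumerate}
In particular every sheaf outside $\SB(\rho(\theta))$ lies in $\A_{\theta,\beta}$.
\end{proposition}
\begin{proof}
Take a section on $\U$. If $F$ is stable, then by Lemmas \ref{divisors} and \ref{brick} (the latter for $\theta_0$) each prime divisor of $M$ is dominated by a divisor of $\M\cap\U$. So the section is regular on the normal space $M$. If $F$ is not stable, apply this to the moduli space $M'$ for $\theta+\eps\kappa$. The morphism $M'\to M$ is proper and surjective, and the function field of $M$ is algebraically closed in that of $M'$. Hence the section descends to $M$.

The converse is a variant of Langton's argument. Take a section on $M$, and a family $\mathcal F$ in $\U$ over a smooth curve, with special fibre $E$ and generic fibre in $\M$. After a base change, of ramification index $j$ say, there is a family $\mathcal F'$ in $\M$ and a map $\mathcal F\to\mathcal F'$ which is generically an isomorphism. Its cone is killed by $t^N$, where $t$ is a local parameter and $N\gg0$. Let $Q$ be the push-forward of the cone to $S$. Reducing modulo $t^N$ gives a triangle $\mathcal F_N\to\mathcal F'_N\to Q\oplus Q[1]$ on $S$, with $\mathcal F_N\in\Coh^\beta$ and $\mathcal F'_N\in\A_{\theta,\beta}$. Therefore $Q\in\Coh^\beta$, and there is an exact sequence
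$$0\to Q\to\mathcal F_N\to\mathcal F'_N\to Q\to0.$$
The subobject $G'=G^{\oplus j}$ of $\mathcal F_N$ satisfies $\theta(G')\leq\theta(G'\cap Q)\leq\theta(Q)$, because $\theta$ is $\leq0$ on subobjects of $\mathcal F'_N$ and $\geq0$ on its quotients. The determinant line bundle for $\mathcal F$ is that for $\mathcal F'$, twisted by $n\theta(Q)$ times the special point. So the section vanishes to order at least $nj\theta(G)$ after the base change. Taking $G=0$ shows that it is regular on $\U$, and the general case is $(b)$.
\end{proof}

\section{Variation of stability in the anticanonical direction}\label{secflow}
\noindent We follow the forms $\theta+s\kappa$ as $s$ decreases from $\infty$ to $0$. Call a test object {\bf elementary} if, up to shift, it is a stable bundle or a line bundle on a $(-1)$-curve.

\begin{proposition}\label{stop}
Let $\theta\in v^\perp$ be rational, with $\xi=\rho(\theta)$ effective. Suppose that $\theta(\pt)>0$, or that $\theta(\pt)<0$ and $B=0$. There is a least $s_0\geq0$ such that $\theta_s:=\theta+s\kappa$ is good for all $s\geq s_0$. If $s_0>0$, then for suitable $s<s_0$, arbitrarily close to $s_0$, there is an elementary test object $z$, orthogonal to $F$, with
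\begin{equation}\label{obs}
\Theta_z\subset\SB(\xi),\qquad\theta_s(z)>0,\qquad\theta_s(z(K))>0.
\end{equation}
If $\theta(\pt)>0$ and $r(z)>0$, then either $\mu(z)\leq b(\theta_{s_0})+\delta$, or $z=y(H)$ with $y$ as in Lemma \ref{semi}$(i)$ for $\theta_{s_0}$.
\end{proposition}

We call $z$ an {\bf obstruction} for $\theta$; the divisor $\Theta_z$ may be zero. Goodness can fail in two ways, and we treat them in two lemmas. In the first, $F$ becomes strictly semistable.

\begin{lemma}\label{semi}
Let $\theta$ be rational and good, with $\theta(\pt)>0$ and $\rho(\theta)$ big. Suppose that $F$ is not stable in $\A_{\theta,\beta}$. Then there are an exceptional object $y$ and an exact sequence in $\A_{\theta,\beta}$ of one of the forms
\begin{enumerate}[$(i)$]
\item $0\to y^{\oplus h}\to F\to F'\to0$, with $\chi(v,y)=0$ and $\chi(y,v)=h>0$;
\item $0\to F'\to F\to y^{\oplus h}\to0$, with $\chi(y,v)=0$ and $\chi(v,y)=h>0$.
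\end{enumerate}
In both cases $q(F')=q(v)$.
\end{lemma}
\begin{proof}
By Prop.~\ref{sections}, $\dim M=q(v)+1$. Let $(Q,(n_i))$ be the Ext-quiver at the image of $F$ in $M$. This point is general, so all nearby polystable objects have the same type. Hence the quiver $Q^\circ$ obtained by removing the loops has no oriented cycles, $n_i=1$ at each vertex with loops, and the number of loops is $q(v)+1$. So $F$ is a brick representation of $Q^\circ$ whose Euler characteristic is $1$. That is, it is an exceptional representation, and it is not simple.

By Schofield induction \cite{Sch1,Rin}, such a representation has an exact sequence
$$0\to X^{\oplus j}\to F\to Y^{\oplus k}\to0,\qquad j,k\geq1,$$
where $X,Y$ are exceptional representations of $Q^\circ$, the groups $\Hom(X,Y)$, $\Hom(Y,X)$ and $\Ext^1(X,Y)$ vanish, and $j^2+k^2-hjk=1$ for $h=\ext^1(Y,X)$. Each vertex with loops lies in the support of exactly one of $X$ and $Y$, whose exponent is then $1$. So also on $S$ we have $\chi(X,Y)=0$ and $\chi(Y,X)=-h$.

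Suppose that both supports contain such a vertex. Then $j=k=h=1$, and $q(X),q(Y)\geq0$, and $(X,Y)=1/2$. By Cor.~\ref{signature} one of them has $q=0$, hence even rank and degree. This contradicts \eqref{skew}, since $\chi(X,Y)-\chi(Y,X)=1$.

So exactly one of $X,Y$ avoids the loops; call it $y$. It is exceptional on $S$. The other has exponent $1$, so $y$ has exponent $h$, and the numerical statements follow.
\end{proof}

In the second case the form ceases to be admissible.

\begin{lemma}\label{exit}
Let $\theta_0$ be admissible, and $\beta+\delta<\mu(v)$. Let $\mathcal S$ be a set of stable objects of $\A_{\theta_0,\beta}$, with finitely many classes, on which $\kappa$ vanishes. Suppose that $\eps>0$ is small and that $\theta=\theta_0-\eps\kappa$ is not admissible. Then there is a stable bundle $x$, with slope in $(\beta,\beta+\delta]$ and $\Phi_\theta(x)>0$, which is orthogonal to every $E\in\mathcal S$.
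\end{lemma}
\begin{proof}
Each $E\in\mathcal S$ has positive rank and slope $\mu(v)$. So $\Psi:=(\mu(v)+\delta/2)r-d$ satisfies $\Psi(E)>0>\Psi(E(H))$.

The objects of $\mathcal S$ of class $e$ remain stable for all forms in a fixed neighbourhood of $\theta_0$ in $e^\perp$. Hence, for a proper non-zero subobject $I\subset E$ in $\Coh^\beta$, the number $-\theta(I)$ is at least a constant times the distance from the class of $I$ to $\R e$. This distance is bounded away from $0$, and $(d-\beta r)(I)$ is bounded. So there is a constant $C$, independent of $\eps$, such that
\begin{equation}\label{gap}
\Psi(I)-C\theta(I)>0,\qquad\Psi(J(H))-C\theta(J)<0
\end{equation}
for all non-zero subobjects $I$ and quotients $J$ of objects $E\in\mathcal S$, including $E$ itself.

Extend $\Phi=\Phi_\theta$ to the torsion free sheaves $N$ with slopes in $(\beta,\beta+\delta]$, by summing over the Harder--Narasimhan factors. By \eqref{twist},
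\begin{equation}\label{max}
\Phi(N)=\theta(N)-\max_{N'\subset N}(d-br)(N')=\theta(N(K))-\max_{N\twoheadrightarrow N''}(br-d)(N'').
\end{equation}
For small $\eps$ we have $Cm(\theta)<\delta/4$, so $\Xi:=\Psi-C\Phi\geq\delta r/4$ on these sheaves. As $\theta$ is not admissible, some of them have $\Phi>0$. The semistable ones with $\Phi>0$ and bounded rank have finitely many classes, so we can choose one, $x$, with $\Xi(x)$ minimal. Then $x$ is stable and locally free. By additivity, no $N$ has both $\Phi(N)>0$ and $\Xi(N)<\Xi(x)$.

Both $x$ and $x(K)[1]$ lie in $\Coh^\beta$. By Serre duality it is enough to exclude non-zero maps $x\to E$ and $E\to x(K)[1]$.

Let $x\to E$ have image $I\neq0$ and kernel $N$. Then $N$ is a sheaf, and $0\to H^{-1}(I)\to N\to x$ is exact. So $N$ has slopes in $(\beta,\beta+\delta]$, and the first maximum in \eqref{max} is no larger for $N$ than for $x$. Hence $\Phi(N)\geq\Phi(x)-\theta(I)>0$, and $\Xi(N)<\Xi(x)$ by \eqref{gap}. This is impossible.

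Let $E\to x(K)[1]$ have image $J\neq0$. Its cokernel is $N(K)[1]$ for a sheaf $N$, and $x\to N\to H^0(J)(H)\to0$ is exact. So $N$ has slopes in $(\beta,\beta+\delta]$, and the second maximum in \eqref{max} is no larger for $N$ than for $x$. Hence $\Phi(N)\geq\Phi(x)+\theta(J)>0$, and again $\Xi(N)<\Xi(x)$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{stop}]
By \eqref{dualz} we may assume that $\theta(\pt)=1$. Write $\theta_s=\theta_{w_s}$. For $s\gg0$ we have $\Delta(w_s)\geq1$, and the stable sheaf $F$ is stable in the large volume limit, so $\theta_s$ is good. Admissibility and semistability are closed conditions. Moreover $b=\mu(v)$ is impossible for an admissible form vanishing on $v$, by \eqref{Phi} and $\Delta(v)>1/2$. So $s_0$ exists. Suppose that $s_0>0$, and choose $\beta$ for $\theta_{s_0}$ with $\beta+\delta<\mu(v)$. Note that $\SB(\rho(\theta_s))\subset\SB(\xi)$ for rational $s\geq0$.

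Suppose first that $F$ is stable in $\A:=\A_{\theta_{s_0},\beta}$. Then it is stable for all $s$ near $s_0$. By Prop.~\ref{sections}, every $E\notin\SB(\xi)$ is semistable on both sides of $s_0$, so $\kappa$ vanishes on its stable factors in $\A$. Since $s_0$ is least, there are non-admissible $\theta_s$ with $s$ arbitrarily close to $s_0$. Apply Lemma \ref{exit} to the set of these factors, and take $z=x$.

Suppose now that $F$ is not stable. By \eqref{schof}, $\kappa$ is non-zero on its proper subobjects in $\A$, so $s_0$ is rational. The class $\rho(\theta_{s_0})$ is big, so Lemma \ref{semi} applies. Every $E\notin\SB(\xi)$ lies in $\A$, and hence has no $\Ext^{\geq2}$ with $y$.

In case $(i)$, $y$ is a stable bundle with $\kappa(y)=-h<0$. So $\Hom(E,y)=0$, and then $\RHom(E,y)=0$. Take $z=y(H)$. We have $\theta_{s_0}(z)>0$ by \eqref{twist}, and $\theta_s(z(K))>0$ for $s<s_0$.

In case $(ii)$, $\kappa(y)=h>0$. So $y$ is a bundle of slope $>\mu(v)$, or $\ol_\ell(k)$, or $x[1]$ with $\mu(x)\leq\beta$. In each case $\Hom(y,E)=0$, and then $\RHom(y,E)=0$. Take $z=y[-1]$. We have $\theta_{s_0}(z(K))=(d-br)(y)>0$, and $\theta_s(z)>0$ for $s<s_0$.
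\end{proof}

\section{Cones of divisors and base loci}\label{seccones}
\noindent An obstruction with $\Theta_z=0$ gives an element of $\ker\rho$. We show that a suitable lift of a divisor class to $v^\perp$ avoids all such obstructions, and then prove the theorems.

\subsection{Objects orthogonal to $\U$}\label{secW}
We exchange the roles of $v$ and $w$. The form $\varphi:=\chi(-,v)=\theta_{v(H)}$ is admissible by Lemma \ref{adm}, and its interval is $[\mu(v),\mu(v)+\delta]$.

Let $\mathcal Y$ be the set of stable sheaves $y$ with $\chi(y,v)=0$ and $\mu(v)<\mu(y)<\mu(v)+\delta$. By \eqref{Phi} they are exceptional, with finitely many classes, and by stability they are orthogonal to all of $\U$. Fix $\gamma$ slightly larger than $\mu(v)$, and set
$$\W:=\A_{\varphi,\gamma}[-1],\qquad\mathcal C:=\{w\in\ker\varphi\mid q(w)\geq0,\ d(w)\leq\gamma\,r(w)\}.$$
We use the following properties.
\begin{enumerate}[(W1)]
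\item For $W\in\W$ and $E\in\U(nv)$, the complex $\RHom(W,E)$ sits in degrees $0,1$, by \eqref{amp} and Serre duality. So $W$ defines a determinantal section on $\U(nv)$, and is orthogonal to $E$ if and only if all its simple factors are.
\item An indecomposable test object orthogonal to $F$ lies in $\W$, unless it is a bundle of slope $>\mu(v)$. This is the easy implication of Th.~\ref{faltings}. So an obstruction lies in $\W$ or in $\mathcal Y$, and $y[-1]\in\W$ for $y\in\mathcal Y$.
\item For $W\in\W$ we have $\kappa(W)\leq0$, by Lemma \ref{her}$(a)$. For $y\in\mathcal Y$ we have $\chi(y,W)\leq0$, by Lemma \ref{her}$(c)$ applied to $y[1]\in\A_{\varphi,\gamma'}$ with $\gamma'>\mu(y)$.
\item If $\theta_w$ is good, then $w\in\mathcal C$, by Prop.~\ref{exist}. By Cor.~\ref{signature}, two non-zero classes of $\mathcal C$ with $(w,w')\leq0$ are proportional.
\end{enumerate}

Let $D$ be zero, or a fixed prime divisor other than $B$. Let $\W_D\subset\W$ consist of the objects orthogonal to all sheaves outside $D$. It is closed under subobjects, quotients and extensions. A general deformation of an object of $\W_D$ is again in $\W_D$, because the multiples of $D$ do not move.

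\begin{lemma}\label{acyclic}
Suppose that $\W_D$ contains an object of non-zero rank. Then its simple objects are exceptional, finite in number, and their Ext-quiver has no oriented cycles.
\end{lemma}
\begin{proof}
It suffices to exclude oriented cycles, loops included, since the Euler matrix is then unipotent. Suppose that there is one. By \ref{moduli}, there is a simple $W\in\W_D$ which lies on a component of positive dimension of its moduli space. In particular $q(W)\geq0$. The section defined by $F$ on this component has a zero, by Cor.~\ref{ample}. So the component contains an object $W'$ which is not orthogonal to $F$.

If $r(W)\neq0$, put $z=0$ and $U=W$. Otherwise choose a simple $z\in\W_D$ of non-zero rank. By \eqref{skew} there is a non-split extension $U$ of $W$ and $z$, in one of the two orders. In both cases $U\in\W_D$ is a brick with $r(U)\neq0$ and $q(U)\geq0$.

By Lemma \ref{brick}, a general deformation of $U$ is, up to shift and duality, a stable sheaf. Let $\mathfrak N$ be the component of the moduli stack of $\W$ containing $U^{\oplus2}$. Its general object is, up to shift, a semistable bundle orthogonal to $F$. If $r(U)<0$, then $B=0$ by \ref{dual}, and we dualize. By Lemma \ref{adm}$(a)$ and Th.~\ref{faltings}, the form $\theta:=\theta_U$ is good.

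Since $\rho(\theta)$ is a multiple of $D$, the space $M$ of Prop.~\ref{sections} is a point, by Cor.~\ref{ample}. So the Ext-quiver of the stable factors of $F$ has no oriented cycles. Then, for every $n$, the component of $\M_{\theta,\beta}(nv)$ containing $F^{\oplus n}$ also has a point as moduli space. By \eqref{amp}, the sections defined by the general objects of $\mathfrak N$ extend to this component, so they are proportional. By continuity, all objects of $\mathfrak N$ define proportional sections on the irreducible stack $\U(nv)$.

The section of $(W'\oplus z)^{\oplus2}\in\mathfrak N$ vanishes at $F^{\oplus n}$, and that of $U^{\oplus2}$ does not. So the former is identically zero, for every $n$. This contradicts Th.~\ref{faltings} for $\varphi$.
\end{proof}

\subsection{Lifting a divisor class}
\begin{proposition}\label{lift}
Let $\xi$ be a non-zero rational movable class, and set $D=0$; or let $\xi$ be the class of a fixed prime divisor $D\neq B$ which is not the support of $\Theta_z$ for any elementary $z$. Then $\xi=\rho(\theta)$ for a rational form $\theta$ such that:
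\begin{enumerate}[$(i)$]
\item either $\theta$ is good,
\item or $\theta(\pt)=0$, and there are rational good forms $\theta+\eps_n\eta+s_n\kappa$, where $\rho(\eta)$ is effective, and $\eps_n,s_n\geq0$ tend to $0$.
\end{enumerate}
In $(ii)$, either $\eta(\pt)>0$ or all sheaves in $\U$ are locally free.
\end{proposition}
\begin{proof}
By hypothesis, for $t\geq0$ every obstruction for a lift of $\xi+t\rho(\kappa)$ has $\Theta_z=0$. So it lies in $\W_0$ or in $\mathcal Y$.

\smallskip
\emph{Case 1: $\W_0$ contains an object of non-zero rank.} Then $\rho$ is not injective, so all sheaves in $\U$ are locally free. Let $z_1,\dots,z_k$ be the simple objects of $\W_0$. By Lemma \ref{acyclic} there are classes $p_i$, which are non-negative combinations of the $z_j$, with $\chi(p_i,z_j)=\delta_{ij}$. They satisfy $\rho(\theta_{p_i})=0$.

Call $\theta$ \emph{safe} if $\theta(z_i)\leq0$ for all $i$, and $\theta(y(K))\leq0$ for all $y\in\mathcal Y$. The safe forms make up a convex cone, which contains $\kappa$. By \eqref{obs}, a safe rational lift of $\xi+t\rho(\kappa)$ has no obstruction, so it is good if $\theta(\pt)\neq0$. Choose $i$ with $r(p_i)\neq0$, and put $\eta=\kappa-c\,\theta_{p_i}$ for a small rational $c>0$. This is a safe lift of $\rho(\kappa)$ with $\eta(\pt)\neq0$. Thus every safe rational lift $\theta$ of $\xi+t\rho(\kappa)$ is a limit of good forms $\theta+\eps\eta$.

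It remains to find a safe lift of $\xi$. Let $\theta^+$ be a rational lift vanishing on all the $z_i$, and put $\kappa^+=\kappa-\sum\kappa(z_i)\theta_{p_i}$, which also vanishes on them. By (W3), $\kappa^+(y(K))\leq\kappa(y(K))<0$ for $y\in\mathcal Y$. So there is a least $t\geq0$ such that $\theta_w:=\theta^++t\kappa^+$ is safe. We have $w\in\mathcal C$ and $w\neq0$. If $t>0$, then $\theta_w(y(K))=0=\theta_w(y)$ for some $y\in\mathcal Y$. By \eqref{skew} this says that $d(w)=\mu(y)r(w)$, contradicting Cor.~\ref{signature}. So $t=0$.

\smallskip
\emph{Case 2: all objects of $\W_0$ have rank zero.} Then $\mathcal Y=\emptyset$, and the obstructions with $\Theta_z=0$ have the form $\ol_\ell(k)[-1]$. Let $R$ be the span of the objects of this form in $\W_0$. On $R$ the form $q$ is $c_1^2$, so it is non-degenerate, or has a radical spanned by a class $z_0\in\mathcal C$ with $\kappa(z_0)<0$. Hence, by adding an element of $R$ to any $w$, we can arrange that
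\begin{equation}\label{adjust}
(w,z)=s_1\kappa(z)\quad\text{for all }z\in R,
\end{equation}
where $s_1$ is a constant, equal to $0$ in the non-degenerate case. This changes neither $\rho(\theta_w)$ nor $r(w)$.

Suppose that $r(w)\neq0$, and that Prop.~\ref{stop} gives $s_0>0$ for $\theta_w$. Write $\theta_s=\theta_{w_s}$, so that $(w_s,z)=(s_1-s)\kappa(z)$ on $R$. We have $s_1<s_0$, because in the degenerate case $(w_{s_0},z_0)>0$ by (W4). An obstruction has $(w_s,z)<0$ by \eqref{obs}. So for $s$ near $s_0$ it is not of the above form, and $\Theta_z\neq0$.

Therefore, if $\xi$ has a lift with $\theta(\pt)\neq0$, it has a good lift. Note that $\theta(\pt)<0$ forces $B=0$, by \ref{dual}.

Suppose that all lifts of $\xi$ have $\theta(\pt)=0$. Then $\theta\mapsto\theta(\pt)$ descends to a linear form $\deg$ on $N^1(\U)$. Since $\rho(\kappa)$ is big and has degree $0$, there is a prime divisor $D_1$ with $\deg D_1>0$. Let $\theta$ and $\eta$ be lifts of $\xi$ and $D_1$ satisfying \eqref{adjust}, and let $s_0(\eps)$ be given by Prop.~\ref{stop} for $\theta+\eps\eta$. If $s_0(\eps)\to0$ along a sequence $\eps\to0$, we get $(ii)$.

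Otherwise, after rescaling, the good forms $\theta+\eps\eta+s_0(\eps)\kappa$ converge along a sequence to some $\theta_{w_*}$, where $w_*\in\mathcal C$ has rank $0$ and $\rho(\theta_{w_*})$ is big. Along this sequence $b\to-\infty$. We have obstructions $z_\eps\in\W$, with $q(z_\eps)\geq-1$, whose theta divisors are non-zero and supported on $D\cup D_1$.

Suppose that their classes are unbounded. A limit direction $z_*$ lies in $\mathcal C$ and has $(w_*,z_*)\leq0$, so it is proportional to $w_*$. Then $\rho(\theta_{w_*})$ is a combination of $D$ and $D_1$ of degree $0$. So it is a multiple of $D$, and is not big.

Hence we may assume that the class $z$ of $z_\eps$ is constant. We have $r(z)=\deg\Theta_z>0$, since otherwise $\Theta_z$ would be supported on $D$. As $b\to-\infty$, the last assertion of Prop.~\ref{stop} gives $z=y(H)$, with $y$ as in Lemma \ref{semi}$(i)$. The class $u=v-hy$ of $F'$ lies in $\Coh^\beta$ for $\beta\to-\infty$, so $r(u)\geq0$. Also $q(u)>0$ and $\theta_{w_*}(u)=0$, so $r(u)\neq0$ by the Hodge index theorem. Thus
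$$r(v)>h\,r(y)=r(v)\,r(y)^2\,(\mu(v)-\mu(y)).$$
This gives $\mu(v)-\mu(y)<1\leq\delta$, so $z\in\mathcal Y$, a contradiction.
\end{proof}

\begin{corollary}\label{detect}
Let $\xi$ and $\theta$ be as in Prop.~\ref{lift}. In case $(ii)$, $\theta=\theta^L$ with $L$ nef. For $E\in\U$ the following are equivalent:
\begin{enumerate}[$(1)$]
\item $E\notin\SB(\xi)$;
\item $E$ is $\theta$-semistable, which in case $(ii)$ means slope semistable for $L$;
\item some test object $W$, with $\theta_W$ a positive multiple of $\theta$, is orthogonal to $E$.
\end{enumerate}
\end{corollary}
\begin{proof}
Clearly $(3)$ implies $(1)$. In case $(i)$ the other implications are Prop.~\ref{sections} and Th.~\ref{faltings}, together with \ref{dual} if $\theta(\pt)<0$.

In case $(ii)$ we may assume, by duality, that $\eta(\pt)>0$. Let $E\notin\SB(\xi)$, and fix a very general curve through $E$. Let $\theta_n$ be the good forms in $(ii)$. Multiplying sections of $\xi$, $\rho(\eta)$ and $\rho(\kappa)$, we get effective $\Q$-divisors in the classes $\rho(\theta_n)$ whose order at $E$ along the curve tends to $0$. Since $b(\theta_n)\to-\infty$, any subsheaf $G\subset E$ is a subobject in $\Coh^\beta$ for large $n$. So $\theta^L(G)\leq0$ by Prop.~\ref{sections}$(b)$. Taking $G=E(-C)$ for curves $C$ shows that $L$ is nef, and we get $(2)$.

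Assume $(2)$. If $L$ is big, it is the pull-back of an ample class under a blow-down $\pi$, for which $\pi_*E$ is semistable. By the Mehta--Ramanathan theorem \cite[\S7.2]{HL}, $E$ restricts to a semistable bundle on a general curve $C$ in a multiple of $L$. If $L$ is not big, it is a multiple of a conic $C$, and $E$ is semistable on the general conic by the relative Harder--Narasimhan filtration. In both cases Faltings' theorem gives a bundle $G$ on $C$ with $\RHom_S(G,E)=0$. Take $W=G[-1]$.
\end{proof}

\subsection{Proofs of the main results}\label{proofs}
\begin{proof}[Proof of Th.~\ref{main}$(c)$]
By Cor.~\ref{detect} and its proof, $D$ is the support of some $\Theta_W$ where, up to shift, $W$ is a semistable bundle, or $\ol_\ell(k)$, or a bundle on a nef curve. In the first case $W\in\W_D$, because a test bundle of slope $>\mu(v)$ has $\Theta_W=0$. Some simple factor of $W$ has a non-zero theta divisor, which is supported on $D$. This factor is exceptional by Lemma \ref{acyclic}.
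\end{proof}

\begin{proof}[Proof of Th.~\ref{base}]
Statement $(b)$ follows from Cor.~\ref{detect}; for the model, use Prop.~\ref{sections}$(a)$ and Cor.~\ref{ample}.

For $(a)$, choose $n$ such that $|n\xi|$ has base locus $\SB(\xi)$. Write $n\xi=P+N$, where $N$ is the fixed part. Then $P$ is movable, and $\SB(P)\cup N\subset\SB(\xi)$. Each component of $N$ is a fixed divisor: if a multiple of it moved, it would not lie in $\SB(\xi)$. By Th.~\ref{main}$(c)$, a multiple of $N$ has the form $\Theta_W+kB$. By Cor.~\ref{detect}, a sheaf outside $\SB(\xi)$ avoids a theta divisor in some multiple of $P$. Taking direct sums of test objects, we get $(a)$.
\end{proof}

\begin{proof}[Proof of Th.~\ref{main}$(a)$ and $(b)$]
Part $(a)$ was proved in \ref{dual}. In $(b)$, the description of $\Eff(\U)$ follows from Th.~\ref{base}$(a)$, and that of $\Mov(\U)$ from Cor.~\ref{detect}.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{anyL}]
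For any polarization, there is no $\Ext^2$ between slope semistable sheaves of the same slope. So \eqref{schof} applies at each of the finitely many walls between $L$ and $H$. It shows that a general sheaf of $M$ is stable for $H$, so that \eqref{hyp} holds, and that a general sheaf in any prime divisor of $M$ lies in $\U$. Hence an open subset of $M$, with complement of codimension at least $2$, is the moduli space of an open substack of bricks in $\U$. The statement follows from Th.~\ref{main}$(b)$ by restriction.
\end{proof}

\end{document}
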